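\documentclass[twoside,10pt]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\Gm{\mathbb{G}_m}
\def\O{\mathcal{O}}
\def\U{\mathcal{U}}
\def\spec#1{\mathrm{Spec}(#1)}
\def\carac#1{\mathrm{char}(#1)}

\begin{document}

\title[Murthy's splitting conjecture in any characteristic]{Top cohomology, Mennicke symbols and Murthy's splitting conjecture in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a smooth affine algebra of dimension $d\geq 2$ over an algebraically closed field of arbitrary characteristic. We prove Murthy's conjecture that a projective $A$-module of rank $d-1$ has a free summand of rank one if and only if its top Chern class is zero. We then remove the smoothness assumption, the Chern class being taken in Fulton's cohomology ring. The same method gives $SL_{d+1}(A,I)/E_{d+1}(A,I)\simeq SK_1(A,I)$ for any ideal $I$, whether $A$ is smooth or not.
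\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the splitting problem for projective modules. Let $A$ be an affine algebra of dimension $d$ over an algebraically closed field $k$, and let $P$ be a projective $A$-module of rank $n$. We say that $P$ \emph{splits} if $P\simeq Q\oplus A$ for some $Q$. This always happens when $n>d$ (\cite{Serre58}). When $n=d$, it happens exactly when the top Chern class of $P$ is zero (\cite{Murthy94}, and \cite{Krishna19} for singular algebras). Murthy asked whether, for smooth $A$, the class $c_{d-1}(P)\in CH^{d-1}(A)$ is still the only obstruction when $n=d-1$ (\cite{Murthy99}). The affirmative answer is known as \emph{Murthy's splitting conjecture}. Asok and Fasel proved it for $d=3,4$ when $\carac k\neq 2$ (\cite{AF14}, \cite{AF15}), and Asok, Bachmann and Hopkins proved it for all $d$ when $\carac k=0$ (\cite{ABH}). In positive characteristic and arbitrary dimension, the closest result we know of is a weaker statement over $\overline{\mathbb F}_p$ due to Das (\cite{Das}). Our first goal is to prove the conjecture in every dimension and in every characteristic (Theorem \ref{smooth}).

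By the work of Morel there are two obstructions to splitting $P$, and the difficult one lies in the top cohomology group $H^d$ of the $\A^1$-homotopy sheaf $\pi_{d-1}(\A^{d-1}-\{0\})$. The earlier proofs compute this sheaf. In \cite{ABH}, the computation rests on a motivic Freudenthal theorem in characteristic $0$ and on the determination of the first stable stem in \cite{RSO}. We avoid computing it. Our starting point is an argument in Fasel's paper on Mennicke symbols (\cite[proof of Proposition 3.2]{Fasel}, see also \cite{FRS}), where a top cohomology group is identified with $CH^d/2$ and vanishes because zero-cycles are divisible. We show that the top cohomology of \emph{any} strictly $\A^1$-invariant sheaf vanishes as soon as its local cohomology at closed points is a torsion group. This turns the problem into a rational one. The latter is solved by Suslin's $n!$ theorem, following the idea used by Asok, Fasel and Hopkins to describe the rational homotopy type of $\A^n-\{0\}$ (\cite{AFH}). The resulting proof is short, and it does not use \cite{ABH} or \cite{RSO} even in characteristic $0$.

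In the second half of the paper, we drop all assumptions on the singularities of $A$. We prove that a projective module of rank $n\geq \max(1,d-1)$ over an arbitrary affine $k$-algebra splits if and only if $c_n(P)=0$ in the cohomology ring defined by Fulton in \cite{Fulton75} (Theorem \ref{main}). Since $\A^1$-homotopy theory does not apply to $\spec A$, we work on a smooth scheme containing it and show that the obstructions vanish along $\spec A$. A twisted form of the weak Mennicke symbol of \cite[\S 1.5]{Fasel} takes care of the singular locus. As consequences, we find that a module of rank $d-1$ which maps onto a complete intersection of height $d-1$ splits, and we determine which projective modules need two generators fewer than the Forster-Swan bound. We also obtain a prestabilization theorem for $K_1$ of singular algebras and of ideals, extending a theorem of Rao and van der Kallen (\cite{RvdK}).

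Here is the plan of the paper. Section \ref{sheaves} collects the facts from $\A^1$-homotopy theory that we use, and proves two vanishing theorems on smooth schemes. In Section \ref{splitting}, we show that the relevant local cohomology group is torsion and we deduce Murthy's conjecture. Singular algebras are treated in Section \ref{singular}, by means of a moving lemma, Mennicke symbols and a rigidity property of cohomology with supports. The applications are in Section \ref{applications}.

\subsection*{Conventions}
The field $k$ is algebraically closed, of any characteristic. An affine algebra is a finitely generated commutative $k$-algebra, and a smooth scheme is smooth, separated and of finite type over $k$. Projective modules are finitely generated of constant rank. If $a$ is a function on $X$, then $V(a)$ is its zero scheme and $X_a=X-V(a)$. Unless otherwise stated, sheaves and cohomology are taken in the Nisnevich topology, and $\pi_j$ denotes the $j$-th $\A^1$-homotopy sheaf. We write $S_n$ for $\A^n-\{0\}$, pointed by $(1,0,\ldots,0)$.


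\section{Sheaves and cohomology}\label{sheaves}

The first three parts of this section recall known results, mostly from \cite{Morel12}. The last one contains the two vanishing theorems on which the paper rests.

\subsection{Strictly $\A^1$-invariant sheaves}\label{strict}

A sheaf $F$ of abelian groups on the category of smooth schemes is strictly $\A^1$-invariant if $H^i(X,F)=H^i(X\times\A^1,F)$ for all $i$ and all smooth $X$. This property is stable under kernels and cokernels, and it holds for the abelian $\A^1$-homotopy sheaves of positive degree (\cite[Chapters 5 and 6]{Morel12}). The contraction $F_{-j}$ is the sheaf of pointed maps $\Gm^{\wedge j}\to F$. The functor $F\mapsto F_{-j}$ is exact (\cite[Lemma 7.33]{Morel12}), and so is the functor $F\mapsto F_{-j}(k)$.

By a \emph{coefficient sheaf} we mean a strictly $\A^1$-invariant sheaf $F$ with an action of $\Gm$, possibly trivial. If $L$ is a line bundle on a smooth scheme $X$, we denote by $F(L)$ the twist of $F$ by the $\Gm$-torsor associated to $L$. It is isomorphic to $F$ wherever $L$ is trivial, and we usually keep the letter $L$ for the pull-backs of $L$. For $W\subset X$ closed, the groups $H^i_W(X,F(L))$ are contravariant for all morphisms of smooth schemes and are unchanged when $X$ is replaced by an \'etale neighbourhood of $W$. They are homotopy invariant, as one sees by Mayer-Vietoris.

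If $x\in X$ has codimension $j$, then the local cohomology $H^i_x(X,F)$ is zero for $i\neq j$, and a choice of local parameters gives an isomorphism $H^j_x(X,F)\simeq F_{-j}(k(x))$ which is natural in $F$ (\cite[\S 5.3]{Morel12}). Hence $H^*_W(X,F(L))$ is computed, in both the Zariski and the Nisnevich topology, by the Gersten complex
\begin{equation}\label{gersten}
\ldots\to\bigoplus_{x\in W\cap X^{(j)}}H^j_x(X,F(L))\to\bigoplus_{x\in W\cap X^{(j+1)}}H^{j+1}_x(X,F(L))\to\ldots
\end{equation}
In particular, any class in $H^i_W(X,F(L))$ comes from $H^i_C(X,F(L))$ for some closed subset $C\subset W$ of codimension at least $i$ in $X$. Moreover, any class in $H^i(X,F(L))$ with $i>0$ is Zariski locally trivial.

\subsection{Milnor-Witt $K$-theory}\label{mw}

Let $n\geq 1$. We denote by $K_n^M$, $K_n^{MW}$ and $I^n$ the unramified sheaves associated to Milnor $K$-theory, to Milnor-Witt $K$-theory and to the powers of the fundamental ideal in the Witt ring of symmetric bilinear forms. There is an exact sequence of coefficient sheaves
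\begin{equation}\label{fundamental}
0\to I^{n+1}\to K_n^{MW}\to K_n^M\to 0,
\end{equation}
where a unit $u$ acts by $\langle u\rangle$ and $I^{n+1}$ is the image of $\eta:K_{n+1}^{MW}\to K_n^{MW}$ (\cite{Morel04}; see \cite{Deglise} for an account including characteristic $2$). The action is trivial on $K_n^M$ and on $I^n/I^{n+1}$. The latter sheaf is isomorphic to $K_n^M/2$ (\cite{OVV}, and \cite{Kato82} in characteristic $2$). Recall also that $H^n(X,K_n^M)=CH^n(X)$. As $k$ is algebraically closed, we have $K_0^{MW}(k)=GW(k)=\Z$ and $2\eta=0$.

Finally, $K_n^{MW}$ is the free strictly $\A^1$-invariant sheaf on $\Gm^{\wedge n}$ (\cite[Theorem 3.37]{Morel12}). In other words, evaluation at $1\in (K_n^{MW})_{-n}(k)=\Z$ is an isomorphism
\begin{equation}\label{free}
\mathrm{Hom}(K_n^{MW},F)\simeq F_{-n}(k).
\end{equation}

\subsection{Unimodular elements}\label{obstruction}

For $n\geq 2$, the scheme $S_n$ is $\A^1$-$(n-2)$-connected and $\pi_{n-1}(S_n)=K_n^{MW}$ (\cite[Theorems 6.40 and 7.13]{Morel12}). The endomorphism
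$$\mu_m(x_1,\ldots,x_n)=(x_1^m,x_2,\ldots,x_n)$$
acts on this sheaf by $\sum_{i=1}^m\langle -1\rangle^{i-1}=m$ (\cite[Lemma 3.14]{Morel12}). The homotopy sheaves of $S_n$ do not depend on the base point, because $S_n$ is $\A^1$-simply connected for $n\geq 3$ and $S_2$ is equivalent to the group $SL_2$. Thus $GL_n$ acts on them. Elementary matrices act trivially, so the action factors through the determinant and the $\pi_j(S_n)$ are coefficient sheaves. On $K_n^{MW}$ we recover the action of Section \ref{mw}.

Let $X$ be a smooth affine scheme, let $P$ be a projective $\O(X)$-module of rank $n\geq 2$ and let $L=\det P$. We denote by $Um(P)$ the set of unimodular elements of $P$, so that $P$ splits if and only if $Um(P)\neq\emptyset$. Two unimodular elements are \emph{homotopic} if they are joined by a chain of elements of $Um(P[T])$. For a smooth affine scheme $Y$ with a morphism to $X$, consider the simplicial set
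$$\U(P)(Y)=Um\big(P\otimes\O(Y\times\Delta^\bullet)\big).$$
By Lindel's theorem (\cite{Lindel}) and \cite[Proposition 2.1.1]{AHW2}, it is the homotopy fibre over $P$ of the stabilization map between the singular constructions on the groupoids of vector bundles of ranks $n-1$ and $n$. These two singular constructions satisfy Nisnevich descent on smooth affine schemes (\cite[\S 5]{AHW1}). Hence $\U(P)$ extends to a sheaf of spaces on all smooth schemes mapping to $X$, with the same values on affine schemes. Wherever $P$ is free, this sheaf is the $\A^1$-localization of $S_n$.

The Postnikov tower of $\U(P)$ gives Morel's obstruction theory (\cite[\S 8.2 and Appendix B]{Morel12}, \cite[\S 6]{AF15}). A section over $X$ of the $(j-1)$-th stage lifts to the $j$-th stage if and only if a class in
$$H^{j+1}(X,\pi_j(S_n)(L))$$
is zero, and this class commutes with pull-backs. The tower converges and the above group is zero for $j\geq\dim X$. Therefore $P$ splits if finitely many successive obstructions vanish. The first of them is the Euler class $e(P)\in H^n(X,K_n^{MW}(L))$. The following fact is well known, and we include a proof valid in any characteristic.

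\begin{lem}\label{euler}
If $c_n(P)=0$, then $e(P)$ comes from $H^n(X,I^{n+1}(L))$.
\end{lem}

\begin{proof}
Let $E$ be the complement of the zero section in the vector bundle whose sections are the elements of $P$. The sheaf $\U(P)$ has a tautological section over $E$, so $e(P)$ vanishes on $E$. The kernel of $CH^n(X)\to CH^n(E)$ is $c_n(P)\cdot CH^0(X)=0$. Hence $e(P)$ maps to zero in $CH^n(X)$, and we conclude with (\ref{fundamental}).
\end{proof}

\subsection{Vanishing theorems}

We state the first theorem with supports, as this will be needed for singular algebras.

\begin{thm}\label{top}
Let $Z$ be the spectrum of an affine algebra and let $U\subset Z$ be a smooth open subscheme of pure dimension $d\geq 2$. Let $L$ be a line bundle on $U$ and let $F$ be a coefficient sheaf such that $F_{-d}(k)$ is a torsion group. Suppose that $W\subset U$ is closed in $Z$ and let $\xi\in H^d_W(U,F(L))$. Then $\xi$ vanishes in $H^d_{W^\prime}(U,F(L))$ for some closed subset $W^\prime$ of $Z$ with $W\subset W^\prime\subset U$. In particular, $H^d(Z,F(L))=0$ if $Z=U$.
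\end{thm}

\begin{proof}
By (\ref{gersten}), we may suppose that $\xi$ comes from a class $\xi_x\in H^d_x(U,F(L))$, where $x\in W$ is a closed point. Choose $h\in\O(Z)$ such that $x\in Z_h\subset U$ and $L$ is trivial on $Z_h$. The level set $V(h-h(x))$ is closed in $Z$, is contained in $Z_h$ and has dimension at least $d-1\geq 1$ at $x$. Let $C$ be a closed integral curve in this level set which passes through $x$. We prove that $\xi_x$ vanishes in
$$H^d_C(U,F(L))\simeq H^d_C(Z_h,F),$$
so that $W^\prime=W\cup C$ has the required property.

Consider first the group $H^d_C(Z_h,K_d^{MW})$. On the complexes (\ref{gersten}), the morphism $K_d^{MW}\to K_d^M$ induces the surjection $K_1^{MW}(k(C))\to k(C)^\times$ in degree $d-1$, and an isomorphism in degree $d$ since $GW(k)=\Z$. It follows that
$$H^d_C(Z_h,K_d^{MW})\simeq CH_0(C).$$
As $C$ is affine, this is a quotient of the group of $k$-points of the Jacobian of the smooth projective model of $C$. It is therefore divisible.

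Now $\xi_x$ corresponds to an element of $F_{-d}(k)$, which is killed by some integer $m>0$. By (\ref{free}), there is a morphism $u:K_d^{MW}\to F$ with $mu=0$ such that $\xi_x$ lies in the image of $H^d_x(Z_h,K_d^{MW})$. The homomorphism
$$u_*:H^d_C(Z_h,K_d^{MW})\to H^d_C(Z_h,F)$$
is killed by $m$ and its source is divisible. Hence $u_*=0$, and $\xi_x$ vanishes in the target.
\end{proof}

The next result is standard when $\carac k\neq 2$ (compare \cite[\S 2.1]{Fasel}).

\begin{prop}\label{witt}
Let $U$ be a smooth affine scheme of pure dimension $d\geq 3$ and let $L$ be a line bundle on $U$. Then $H^i(U,I^d(L))=0$ for $i\geq d-2$. Moreover, $H^{d-1}_{V(t)}(U,I^d(L))=0$ for any $t\in\O(U)$.
\end{prop}

\begin{proof}
The second assertion follows from the first one applied to $U$ and $U_t$. Over a field of transcendence degree $d$ over $k$, every $(d+1)$-fold bilinear Pfister form is isotropic by the Tsen-Lang theorem, hence metabolic. Thus $I^{d+1}=0$ on $U$, and $I^d(L)\simeq K_d^M/2$. We may compute in the Zariski topology.

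Suppose that $\carac k\neq 2$. By \cite{Voevodsky}, the group $H^i(U,K_d^M/2)$ is the term $E_2^{i,d}$ of the Bloch-Ogus spectral sequence converging to $H^*_{et}(U,\Z/2)$ (\cite{BO}). We have $E_2^{p,q}=0$ if $q>d$ or $p>q$. For $i\geq d-2$, no differential enters or leaves $E_2^{i,d}$, which is then a subquotient of $H^{i+d}_{et}(U,\Z/2)$. The latter is zero because $U$ is affine and $i\geq 1$.

Suppose next that $\carac k=2$. Then $K_d^M/2$ is the sheaf of logarithmic $d$-forms (\cite[Theorem 2.1]{BK}, \cite{GL}), i.e. the kernel of
$$1-\mathrm C:\Omega^d\to\Omega^d$$
where $\mathrm C$ is the Cartier operator. We claim that $1-\mathrm C$ is surjective on the sections over any connected affine open subset $U^\prime$. Choose a normal projective compactification of $U^\prime$, with boundary divisor $H$. For $m\geq 0$, the $d$-forms with poles bounded by $mH$ form a finite dimensional $k$-vector space. This space is stable under $\mathrm C$, since $\mathrm C(f^2\omega)=f\,\mathrm C(\omega)$. It is the sum of a subspace on which $\mathrm C$ is nilpotent and of a subspace having a basis fixed by $\mathrm C$, and $1-\mathrm C$ is surjective on both since $k$ is algebraically closed. This proves the claim. We obtain an exact sequence of Zariski sheaves
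$$0\to K_d^M/2\to\Omega^d\to\Omega^d\to 0$$
which remains exact on global sections. As $U$ is affine, $H^i(U,K_d^M/2)=0$ for all $i\geq 1$.
\end{proof}


\section{Suslin matrices and the splitting theorem}\label{splitting}

In order to apply Theorem \ref{top} to the sheaf $\pi_n(S_n)$, we have to show that its $(n+1)$-fold contraction is torsion. This can be extracted from the rational computations of \cite{AFH}. We give a direct argument, which like theirs is based on Suslin's theorem.

\subsection{A torsion computation}

Recall that the first row gives $\A^1$-fibre sequences
\begin{equation}\label{fibre}
SL_{n-1}\to SL_n\to S_n.
\end{equation}
By the connectivity of $S_n$, it follows that $\pi_j(SL_n)=\pi_j(SL)$ for $n\geq j+2$. For $j\geq 1$, the latter is the Quillen $K$-theory sheaf $K_{j+1}^Q$, and $(K^Q_{j+1})_{-(j+1)}=\Z$ by the fundamental theorem of $K$-theory.

\begin{lem}\label{suslin}
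Let $n\geq 2$ and $j\in\{n-1,n\}$. Then the cokernel of $\pi_j(SL_n)\to\pi_j(S_n)$ is killed by a power of $(n-1)!$.
\end{lem}

\begin{proof}
The map $SL_2\to S_2$ is an equivalence, so let $n\geq 3$ and put $m=(n-1)!$. The quadric $\sum x_iy_i=1$ in $\A^{2n}$ is equivalent to $S_n$ through the projection to $(x_1,\ldots,x_n)$. On this quadric, $(x_1^m,x_2,\ldots,x_n)$ is the first row of a matrix of determinant $1$ by \cite[Theorem 2]{Suslin77b}. After multiplying on the left by a constant matrix, we may assume that this matrix is the identity at the base point. Thus $\mu_m$ factors through $SL_n$ in the pointed homotopy category, and it suffices to study the cokernel of the endomorphism $\mu$ of $\pi_j(S_n)$ induced by $\mu_m$. For $j=n-1$, we know that $\mu=m$.

Let $j=n$. Pointed endomorphisms of $S_n$ are classified by their degree in $GW(k)$ (\cite[Corollary 6.43]{Morel12}). Hence $\mu_m$ is $m$ times the identity of the simplicial suspension $S_n\simeq\Sigma^{n-1}\Gm^{\wedge n}$, and it acts by $m$ on the $S^1$-stable homotopy sheaves $\pi^s_*(S_n)$. For $n\geq 4$, we have $\pi_n(S_n)=\pi_n^s(S_n)$ by the simplicial suspension theorem (\cite[Theorem 6.61]{Morel12}), and we are done.

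For $n=3$, the same theorem gives $\pi_4(\Sigma S_3)=\pi_3^s(S_3)$. The EHP sequence of \cite[Theorem 1]{AWW} then reads
$$\pi_5(\Sigma S_3\wedge S_3)\to\pi_3(S_3)\to\pi_3^s(S_3).$$
It is natural with respect to $\mu_m$. The left-hand term is the first nonzero homotopy sheaf of $\Sigma S_3\wedge S_3$, and $\Sigma\mu_m\wedge\mu_m$ acts on it by $m^2$. Therefore $(\mu-m^2)(\mu-m)=0$, and the cokernel of $\mu$ is killed by $m^3$.
\end{proof}

\begin{prop}\label{torsion}
For any $n\geq 2$, the group $\pi_n(S_n)_{-(n+1)}(k)$ is torsion.
\end{prop}

\begin{proof}
Consider the exact functor $\rho(F)=F_{-(n+1)}(k)\otimes\Q$. From (\ref{fibre}) we get an exact sequence
$$\pi_{n+1}(SL_{n+2})\to\pi_{n+1}(S_{n+2})\to\pi_n(SL_{n+1})\to K_{n+1}^Q\to 0.$$
The first morphism becomes surjective under $\rho$ by Lemma \ref{suslin}, so $\rho(\pi_n(SL_{n+1}))\simeq\Q$. We also have an exact sequence
$$\pi_{n+1}(SL_{n+1})\to\pi_{n+1}(S_{n+1})\to\pi_n(SL_n)\to\pi_n(SL_{n+1})\to\pi_n(S_{n+1}).$$
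Here the first and the last morphisms become surjective under $\rho$, again by Lemma \ref{suslin}. Since $\rho(\pi_n(S_{n+1}))=\rho(K_{n+1}^{MW})=\Q$, we obtain an exact sequence
$$0\to\rho(\pi_n(SL_n))\to\Q\to\Q\to 0.$$
Hence $\rho(\pi_n(SL_n))=0$. A last application of Lemma \ref{suslin} shows that this group surjects onto $\rho(\pi_n(S_n))$.
\end{proof}

\subsection{Smooth algebras}

Murthy's conjecture now follows.

\begin{thm}\label{smooth}
Let $A$ be a smooth affine algebra of pure dimension $d\geq 2$ over an algebraically closed field, and let $P$ be a projective $A$-module of rank $d-1$. Then $P\simeq Q\oplus A$ for some $Q$ if and only if $c_{d-1}(P)=0$ in $CH^{d-1}(A)$.
\end{thm}

\begin{proof}
The condition is clearly necessary. It is sufficient for $d=2$ because $c_1$ classifies line bundles. Suppose that $d\geq 3$ and $c_{d-1}(P)=0$, and put $X=\spec A$ and $L=\det P$. By Section \ref{obstruction}, there are only two obstructions to splitting $P$. The first one is $e(P)$. It comes from $H^{d-1}(X,I^d(L))$ by Lemma \ref{euler}, and this group is zero by Proposition \ref{witt}. The second one lies in $H^d(X,\pi_{d-1}(S_{d-1})(L))$, which is zero by Proposition \ref{torsion} and Theorem \ref{top}.
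\end{proof}

\begin{rem}
The corresponding statement in rank $d-2$ is false. Mohan Kumar constructed stably free modules of rank $2$ which are not free over smooth affine fourfolds (\cite{MK85}). Such a module has trivial Chern classes and does not split.
\end{rem}


\section{The splitting theorem for singular algebras}\label{singular}

In this section, we extend the two vanishing theorems to an arbitrary reduced closed subscheme $Z$ of a smooth affine scheme $X$. The dimension of $X$ plays no role. We first push the support of a cohomology class away from the singular locus of $Z$, and then show that the class is controlled by its restriction to the smooth locus.

We will use the following lifting property of smooth affine schemes $Y$ (\cite[Tag 07M7]{Stacks}). If $R$ is a $k$-algebra and $J$ is an ideal, then any morphism $\spec{R/J}\to Y$ extends to $\spec{R^\prime}$ for some \'etale $R$-algebra $R^\prime$ with $R/J\simeq R^\prime/JR^\prime$. We call $\spec{R^\prime}$ an affine \'etale neighbourhood of $\spec{R/J}$. If the pair $(R,J)$ is henselian, we can take $R^\prime=R$.

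\subsection{A moving lemma}

The next proof combines the projecting cones of Chow's moving lemma with Gabber's effacement argument (\cite{CTHK}). See \cite{Levine06} for a related moving lemma.

\begin{prop}\label{moving}
Let $X$ be a smooth affine scheme, let $L$ be a line bundle on $X$ and let $F$ be a coefficient sheaf. Let $D\subset X$ be a closed subset of dimension $e<i$. Then any $\alpha\in H^i(X,F(L))$ vanishes on a Zariski neighbourhood of $D$.
\end{prop}

\begin{proof}
We may assume that $X$ is connected of dimension $N$ and that $D\neq\emptyset$. Among the closed subsets $C$ of codimension at least $i$ such that $\alpha$ comes from a class $\xi\in H^i_C(X,F(L))$, choose one for which $C\cap D$ is minimal. We suppose that $C\cap D\neq\emptyset$ and derive a contradiction. Let $\Sigma$ be a finite set of closed points which meets $C\cap D$, every irreducible component of $C$ and every irreducible component of $D$.

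Embed $X$ in an affine space and let $f:X\to\A^N$ be a general linear projection. It is finite, it is \'etale at the points of $\Sigma$, and on closed points it satisfies
\begin{equation}\label{secant}
f(c)\neq f(y)\quad\text{whenever } c\in C,\ y\in D\cup\Sigma\text{ and } c\neq y.
\end{equation}
Indeed, such pairs form a variety of dimension at most $N-i+e<N$, and the equality $f(c)=f(y)$ imposes $N$ independent conditions on $f$.

Put $C_0=f(C)$ and give $C$ and $C_0$ their reduced structures. The fibre of the finite morphism $C\to C_0$ through a point of $\Sigma\cap C$ is a single reduced point, so this morphism is an isomorphism over an open neighbourhood of $f(\Sigma\cap C)$. Let $C^\circ\subset C$ be the set of points above this neighbourhood at which $f$ is \'etale. A section of an \'etale morphism is an open immersion, so $C^\circ$ is open in $f^{-1}(C_0)$. The closed set $f^{-1}(C_0)-C^\circ$ does not meet $\Sigma$, by (\ref{secant}). Choose an open subset $U\supset\Sigma$ which avoids this closed set, on which $f$ is \'etale and on which $L$ is trivial. Put $B=f(C-U)$. Then $U\cap f^{-1}(C_0)=U\cap C$ maps isomorphically onto $C_0-B$. By excision, $\xi|_U=f^*\xi_0$ for some
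$$\xi_0\in H^i_{C_0-B}(\A^N-B,F).$$

By the choice of $\Sigma$, we have $\dim B\leq N-i-1$ and $\dim(D-U)\leq e-1$. Both $B\times f(D)$ and $C_0\times f(D-U)$ therefore have dimension at most $N-2$. It follows that a general linear projection $\psi:\A^N\to\A^{N-1}$ is finite on $C_0$ and separates the two points of any pair of distinct points belonging to one of these products.

Put $Y=\A^{N-1}-\psi(B)$ and $Y_1=Y\cap\psi(C_0)$. We claim that $\xi_0$ vanishes in $H^i_{\A^1\times Y_1}(\A^1\times Y,F)$, where $\A^1\times Y=\psi^{-1}(Y)$. The set $C_0\cap\psi^{-1}(Y)$ is finite over $Y$, hence closed in $\P^1\times Y$. Thus our class extends to a class in $H^i_{\P^1\times Y_1}(\P^1\times Y,F)$ whose restriction to the section $\infty$ is zero. By homotopy invariance on $\P^1-\{0\}$, its restriction to the section $1$ is zero. The claim follows by homotopy invariance on $\A^1$.

Now set
$$\Gamma=(\psi f)^{-1}(\psi(C_0)),\qquad \Gamma_B=(\psi f)^{-1}(\psi(B)),\qquad C^\prime=\Gamma_B\cup(\Gamma-U).$$
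The claim shows that $\xi$ vanishes in
$$H^i_{\Gamma-C^\prime}(U-\Gamma_B,F(L))\simeq H^i_{\Gamma-C^\prime}(X-C^\prime,F(L)).$$
Hence $\alpha$ is supported on $C^\prime$, and then on a closed subset of $C^\prime$ of codimension at least $i$. Let $y\in C^\prime\cap D$ be a closed point. If $y\in\Gamma_B$, then $f(y)\in B$ by the choice of $\psi$, and $y\in C-U$ by (\ref{secant}). If $y\in\Gamma-U$, then $f(y)\in C_0$ by the choice of $\psi$, and again $y\in C-U$. Thus $C^\prime\cap D\subset(C\cap D)-U$, which contradicts the minimality of $C\cap D$.
\end{proof}

\subsection{Twisted Mennicke symbols}

Let $X$ be a smooth affine scheme and let $Q$ be a projective $\O(X)$-module of rank $n\geq 2$ with determinant $L$. Put $M=\O(X)\oplus Q$. The section $(1,0)$ identifies the $n$-th Postnikov stage of $\U(M)$ with the Eilenberg-MacLane space $K(K_{n+1}^{MW}(L),n)$. We get a map
$$\phi:Um(M)\to H^n(X,K_{n+1}^{MW}(L))$$
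which is constant on homotopy classes. It is a twisted version of the weak Mennicke symbol of \cite[\S 1.5]{Fasel}. The endomorphism $(a,q)\mapsto(a^2,q)$ of $\U(M)$ preserves the base point and is locally equal to $\mu_2$. It thus acts by $2$ on $K_{n+1}^{MW}(L)$, which gives the Mennicke relation
\begin{equation}\label{square}
\phi(a^2,q)=2\phi(a,q).
\end{equation}

\begin{lem}\label{radical}
Let $R$ be a ring and let $J$ be an ideal contained in its Jacobson radical. If $M$ is a projective $R$-module of rank at least $2$, then any $v,v^\prime\in Um(M)$ with $v\equiv v^\prime$ modulo $J$ are homotopic.
\end{lem}

\begin{proof}
Write $M=Rv\oplus M^\prime$ and $v^\prime=uv+w^\prime$ with $u\in 1+J$ and $w^\prime\in M^\prime$. Then $v^\prime$ is homotopic to $uv$. If $u_1\in 1+J$, $w\in JM^\prime$ and $\ell:M^\prime\to R$ is linear, then linear homotopies join
$$u_1v,\qquad u_1v+w,\qquad (u_1+\ell(w))v+w,\qquad (u_1+\ell(w))v.$$
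As $M^\prime$ has positive rank, $u-1$ is a sum of elements of the form $\ell(w)$. Hence $uv$ is homotopic to $v$.
\end{proof}

For the sheaf $I^{n+1}$, we can now gain one degree in Proposition \ref{moving}. The extraction of a root at finitely many points is the device used by Suslin in \cite{Suslin77a}.

\begin{prop}\label{mennicke}
Let $X$ be a smooth affine scheme, let $L$ be a line bundle on $X$ and let $n\geq 2$. If $D\subset X$ is a closed subset of dimension at most $n$, then any $\alpha\in H^n(X,I^{n+1}(L))$ vanishes on a Zariski neighbourhood of $D$.
\end{prop}

\begin{proof}
We may replace $X$ by an affine open neighbourhood of $D$ finitely many times. The obstruction to lifting $\alpha$ along the epimorphism $\eta:K_{n+1}^{MW}\to I^{n+1}$ has degree $n+1$. By Proposition \ref{moving}, we may thus assume that $\alpha=\eta\beta$ with $\beta\in H^n(X,K_{n+1}^{MW}(L))$. Take $Q=L\oplus\O(X)^{n-1}$ above. Then $\beta$ is a section of the $n$-th Postnikov stage of $\U(M)$, and the obstructions to lifting it have degree at least $n+2$. Using Proposition \ref{moving} again, we may assume that $\beta=\phi(a,q)$ for some $(a,q)\in Um(M)$.

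Give $D$ its reduced structure and let $J$ be its ideal. By Swan's Bertini theorem (\cite{Swan74}), we may replace $q$ by $q+aq^\prime$ for a general $q^\prime\in Q$ so that the zero scheme of $q$ on $D$ avoids the singular locus of $D$, which has dimension less than $n$, and consists of finitely many reduced points. This does not change the homotopy class of $(a,q)$. As $k$ is algebraically closed, $a$ is a square on this finite scheme. There are then $b\in\O(X)$ and a linear form $\ell$ on $Q$ such that
$$a+\ell(q)\equiv b^2\pmod J.$$
The elements $(a,q)$ and $(a+\ell(q),q)$ are homotopic. Over the ring $\O(X)_{1+J}$, the element $(b^2,q)$ is unimodular, and it is homotopic to them by Lemma \ref{radical}. The same holds over a neighbourhood of $D$. There, (\ref{square}) gives $\alpha=2\eta\,\phi(b,q)=0$.
\end{proof}

\subsection{Rigidity}

The next lemma says that the pull-back of a class with support in $V(a)$ only depends on the morphism modulo $a^2$.

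\begin{lem}\label{first}
Let $p,q:Y\to X$ be morphisms of smooth affine schemes, let $a\in\O(X)$ and put $b=p^*a$. Suppose that $p\equiv q$ modulo $b^2$ and that $q^*a$ generates the ideal $(b)$. Let $L$ be a line bundle on $X$ and let $\theta:p^*L\to q^*L$ be an isomorphism which is the identity modulo $b$. Then for any coefficient sheaf $F$ and any $\xi\in H^i_{V(a)}(X,F(L))$, we have
$$\theta_*p^*\xi=q^*\xi\quad\text{in } H^i_{V(b)}(Y,F(q^*L)).$$
\end{lem}

\begin{proof}
The formula $f\mapsto(1-T)p^*f+Tq^*f$ defines a homomorphism of $k$-algebras
$$\O(X)\to\O(Y)[T]/(b^2T(1-T)).$$
It extends to a morphism $\gamma:\Omega\to X$, where $\Omega$ is an affine \'etale neighbourhood of $V(b^2T(1-T))$ in $Y\times\A^1$. We have $\gamma^*a=b(1+bc)$ for some $c\in\O(\Omega)$. The identity over $V(b)$, the identity over $V(T)$ and $\theta$ over $V(1-T)$ patch to an isomorphism between $p^*L$ and $\gamma^*L$ over $V(bT(1-T))$. We lift it to a homomorphism over $\Omega$, and we let $\Omega^\prime\subset\Omega$ be the open subset where this homomorphism and $1+bc$ are invertible. Then $\Omega^\prime$ is an \'etale neighbourhood of $V(b)\times\A^1$, and $\gamma^*\xi$ belongs to
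$$H^i_{V(b)\times\A^1}(\Omega^\prime,F(p^*L))\simeq H^i_{V(b)\times\A^1}(Y\times\A^1,F(p^*L)).$$
Its restrictions to $T=0$ and $T=1$ are $p^*\xi$ and $\theta_*^{-1}q^*\xi$. They are equal by homotopy invariance.
\end{proof}

Let $Z$ be a closed subscheme of a smooth affine scheme $X$. We say that a cohomology class on $X$ \emph{vanishes along $Z$} if the inclusion factors as $Z\to X^\prime\to X$, where $X^\prime$ is a smooth affine scheme on which the class becomes zero. Observe that $Z$ is then a closed subscheme of $X^\prime$.

\begin{lem}\label{devissage}
Let $t\in\O(X)$ and let $U$ be a smooth affine open subscheme of $Z$ containing $Z\cap V(t)$. If the restriction of $\xi\in H^i_{V(t)}(X,F(L))$ to $H^i_{V(t)}(U,F(L))$ is zero, then $\xi$ vanishes along $Z$.
\end{lem}

\begin{proof}
Let $J$ be the ideal of $Z$. For $y\in J$, denote by $[y]$ the corresponding element of degree $1$ of the symmetric algebra $\mathrm{Sym}(J)$ over $\O(X)$. Let $X^\prime$ be the spectrum of
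$$\mathrm{Sym}(J)/(t^2[y]-y\ ;\ y\in J).$$
Setting $[y]=0$ for all $y$ gives a factorization $Z\to X^\prime\to X$.

We check that $X^\prime$ is smooth. The morphism $X^\prime\to X$ is an isomorphism over $X_t$, and its fibres over $V(t)-Z$ are empty. Near a closed point $x$ of $Z\cap V(t)$, the ideal $J$ is generated by functions $y_1,\ldots,y_c$ with independent differentials, because $x\in U$. Their relations are generated by the Koszul relations, so $X^\prime$ is locally the subscheme of $X\times\A^c$ with equations $y_j=t^2w_j$. At the points above $x$, the differentials of these equations are the $dy_j$. Hence $X^\prime$ is smooth.

On $X^\prime$, the ideal $J$ is contained in $(t^2)$. Thus the subscheme $V(t^2)$ of $X^\prime$ maps to $Z\cap V(t^2)\subset U$. Since $U$ is smooth, this morphism extends to an affine \'etale neighbourhood $Y$ of $V(t^2)$ in $X^\prime$. We obtain two morphisms
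$$p:Y\to X^\prime\to X\qquad\text{and}\qquad q:Y\to U\to X$$
which are congruent modulo $t^2$. After replacing $Y$ by an affine open neighbourhood of $V(t)$, the hypotheses of Lemma \ref{first} hold with $a=t$ and some $\theta$. As $q^*\xi=0$, we get $p^*\xi=0$. By excision, $\xi$ vanishes on $X^\prime$.
\end{proof}

\begin{thm}\label{along}
Let $X$ be a smooth affine scheme, let $L$ be a line bundle on $X$ and let $Z\subset X$ be a reduced closed subscheme of dimension at most $d$.
\begin{enumerate}[(i)]
\item If $d\geq 2$ and $F$ is a coefficient sheaf such that $F_{-d}(k)$ is torsion, then any $\alpha\in H^d(X,F(L))$ vanishes along $Z$.
\item If $d\geq 3$, then any $\alpha\in H^{d-1}(X,I^d(L))$ vanishes along $Z$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a smooth affine open subscheme $U\subset Z$, empty or of pure dimension $d$, such that $D=Z-U$ has dimension at most $d-1$. By Proposition \ref{moving} in case (i) and Proposition \ref{mennicke} in case (ii), the class $\alpha$ vanishes on an open neighbourhood of $D$, which we may take of the form $X_t$. Then $Z\cap V(t)\subset U$, and $\alpha$ comes from a class $\xi$ with support in $V(t)$.

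In case (ii), the restriction of $\xi$ to $U$ is zero by Proposition \ref{witt}. In case (i), Theorem \ref{top} shows that this restriction becomes zero when its support is enlarged to some closed subset $W^\prime$ of $Z$ disjoint from $D$. We then multiply $t$ by a function which is zero on $W^\prime$ and equal to $1$ on $D$. In both cases, Lemma \ref{devissage} applies.
\end{proof}

\subsection{Chern classes}

Let $Z$ be the spectrum of an affine algebra. Following Fulton (\cite[\S 3]{Fulton75}), we set
$$CH^*(Z)=\varinjlim_{Z\to Y}CH^*(Y),$$
where the colimit is taken over all morphisms from $Z$ to smooth quasi-projective schemes. If $Z$ is smooth, this is the usual Chow ring. Any vector bundle on $Z$ is pulled back from some $Y$, and so has Chern classes in $CH^*(Z)$. They are independent of the choices and satisfy the Whitney formula. As the colimit is not filtered, the following lemma requires a proof.

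\begin{lem}\label{chern}
Let $P$ be a projective $\O(Z)$-module and suppose that $c_n(P)=0$ in $CH^n(Z)$ for some $n\geq 1$. Then there exist a closed immersion of $Z$ in a smooth affine scheme $X$ and a projective $\O(X)$-module $\tilde P$ extending $P$ such that $c_n(\tilde P)=0$ in $CH^n(X)$.
\end{lem}

\begin{proof}
Embed $Z$ in an affine space and let $(R,J)$ be the henselization of this space along $Z$. Thus $R$ is the filtered colimit of the rings $\O(X)$, where $X$ runs through the affine \'etale neighbourhoods of $Z$. Write $CH^n(R)$ for the colimit of the groups $CH^n(X)$.

We claim that if $Y$ is smooth and quasi-projective and $p,q\in Y(R)$ are congruent modulo $J$, then $p^*\alpha=q^*\alpha$ in $CH^n(R)$ for any $\alpha\in CH^n(Y)$. By Jouanolou's trick, there is an affine scheme which is a torsor under a vector bundle over $Y$. The points $p$ and $q$ have congruent lifts to this torsor, so we may assume that $Y$ is affine. Choose $a_1,\ldots,a_m$ generating the unit ideal of $\O(Y)$ such that $\alpha$ vanishes on each $Y_{a_j}$, and put
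$$\mathfrak a_j=(p^*a_1^2,\ldots,p^*a_j^2)\subset R.$$
We prove by induction on $j$ that $p^*\alpha=q^*\alpha$ whenever $q\equiv p$ modulo $J\mathfrak a_j$. This is trivial for $j=0$, and it is the claim for $j=m$.

Suppose that $q\equiv p$ modulo $J\mathfrak a_j$. Nakayama's lemma gives $\mathfrak a_j=\mathfrak a_{j-1}+(q^*a_j^2)$. The ideals $\mathfrak b=J\mathfrak a_{j-1}$ and $\mathfrak c=J\,q^*a_j^2$ therefore have sum $J\mathfrak a_j$. So $p$ modulo $\mathfrak b$ and $q$ modulo $\mathfrak c$ patch to a point of $Y$ with values in $R/\mathfrak b\cap\mathfrak c$. The pair $(R,\mathfrak b\cap\mathfrak c)$ is henselian, so this point lifts to some $r\in Y(R)$. By induction, $p^*\alpha=r^*\alpha$. On the other hand, $r\equiv q$ modulo $q^*a_j^2$ and $r^*a_j\in(1+J)q^*a_j$, while $\alpha$ comes from $H^n_{V(a_j)}(Y,K_n^M)$. Lemma \ref{first}, applied on a sufficiently small neighbourhood $X$, gives $r^*\alpha=q^*\alpha$. The claim is proved.

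Any morphism $Z\to Y$ lifts to the above torsor, and hence extends to $\spec R$. By the claim, pulling back along such extensions gives a well defined homomorphism $CH^n(Z)\to CH^n(R)$. The module $P$ extends to a projective module $\tilde P$ on some $X$, since projective modules lift along henselian pairs. Our homomorphism sends $c_n(P)$ to the class of $c_n(\tilde P)$. Therefore $c_n(\tilde P)$ vanishes on a smaller neighbourhood.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $A$ be an affine algebra over an algebraically closed field, and let $P$ be a projective $A$-module of rank $n\geq 1$. Suppose that $\dim A\leq n+1$. Then $P\simeq Q\oplus A$ for some $Q$ if and only if $c_n(P)=0$ in $CH^n(\spec A)$.
\end{thm}

\begin{proof}
If $P\simeq Q\oplus A$, then $c_n(P)=c_n(Q)=0$. Conversely, suppose that $c_n(P)=0$ and let $X$ and $\tilde P$ be as in Lemma \ref{chern}. If $n=1$, then $\tilde P$ is free. Let then $n\geq 2$, and put $d=n+1$, $L=\det\tilde P$ and $Z=\spec A_{\mathrm{red}}$. Unimodular elements lift modulo the nilradical, so it suffices to split $P$ over $Z$. We may therefore replace $X$ by any smooth affine scheme $X^\prime$ through which $Z\to X$ factors.

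By Lemma \ref{euler}, the Euler class of $\tilde P$ comes from $H^{d-1}(X,I^d(L))$. By Theorem \ref{along}(ii), we may assume that it is zero. Choose a section of the $(n-1)$-th Postnikov stage of $\U(\tilde P)$. The obstruction to lifting it lies in $H^d(X,\pi_n(S_n)(L))$, and it vanishes along $Z$ by Proposition \ref{torsion} and Theorem \ref{along}(i). Changing $X$ once more, we obtain a section of the $n$-th stage.

The remaining obstructions have degrees between $d+1$ and $\dim X$. By Proposition \ref{moving}, we can kill them one after the other by passing to affine open neighbourhoods of $Z$. Thus $\tilde P$ has a unimodular element on such a neighbourhood, and we restrict it to $Z$.
\end{proof}

\begin{rem}
When $A$ is singular, Fulton's ring maps to the other cohomology theories in which Chern classes are usually taken, for instance to $K$-cohomology. We do not claim that the vanishing of $c_n(P)$ in those theories is sufficient. The approximation of singular rings by smooth ones is also familiar in $K$-theory, see \cite[Appendix A]{EHKSY}.
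\end{rem}


\section{Generators and prestabilization}\label{applications}

\subsection{Generators of ideals and modules}

The following corollary makes no reference to Chow groups. In top rank, it goes back to Mohan Kumar (\cite{MK84}). In rank $d-1$, Das proved it for modules with trivial determinant over smooth $\overline{\mathbb F}_p$-algebras with $p\neq 2$, and over singular ones when $p\geq d\geq 5$ (\cite{Das}).

\begin{cor}
Let $A$ be an affine $k$-algebra of dimension $d\geq 2$ and let $P$ be a projective $A$-module of rank $n=d-1$. If $P$ maps onto an ideal generated by a regular sequence of length $n$, then $P$ splits.
\end{cor}

\begin{proof}
Let $s:P\to I$ be the surjection and let $a:A^n\to I$ be given by the regular sequence. Choose $M:P\to A^n$ such that $s=aM$. As $a$ induces an isomorphism $(A/I)^n\simeq I/I^2$, the map $M$ is invertible modulo $I$.

Choose a morphism from $\spec A$ to a smooth affine scheme $X$ and a bundle $\tilde P$ on $X$ which pulls back to $P$. Let $E\to X$ be the vector bundle of pairs $(\tilde a,\tilde M)$ with $\tilde a:\O^n\to\O$ and $\tilde M:\tilde P\to\O^n$. Let $Y\subset E$ be the open subset where $\tilde a\tilde M\neq 0$ or $\tilde M$ is invertible. The pair $(a,M)$ defines a morphism $\spec A\to Y$. On $Y$, the sections $\tilde a\tilde M$ and $\tilde a$ have the same zero scheme, which is smooth of codimension $n$. Hence $c_n(\tilde P^\vee)=c_n(\O^n)=0$ in $CH^n(Y)$. Thus $c_n(P)=0$ and Theorem \ref{main} applies.
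\end{proof}

A projective module $P$ of rank $r$ over a noetherian ring of dimension $d$ is generated by $r+d$ elements, by the Forster-Swan theorem. Let $s_j(P)$ be the component of degree $j$ of the inverse of the total Chern class of $P$. The role of $s_d(P)$ in saving one generator was found by Murthy (\cite{Murthy94}); see \cite{AOSS} for a motivic study of the smooth case.

\begin{cor}
Let $A$ be an affine $k$-algebra of dimension $d\geq 2$ and let $P$ be a projective $A$-module of rank $r\geq 2$. Then $P$ is generated by $r+d-2$ elements if and only if $s_{d-1}(P)=0$ and $s_d(P)=0$.
\end{cor}

\begin{proof}
If $P\oplus Q$ is free, then $c_j(Q)=s_j(P)$ for all $j$. This shows that the condition is necessary. Suppose that it holds, and write $P\oplus Q\simeq A^{r+d}$. Applying Theorem \ref{main} twice, we get $Q\simeq Q^\prime\oplus A^2$. The module $P\oplus Q^\prime$ is stably free of rank $r+d-2\geq d$, hence free by Suslin's cancellation theorem (\cite{Suslin77a}).
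\end{proof}

\subsection{Prestabilization}

If $A$ is a noetherian ring of dimension $d$, then $SL_{d+1}(A)\to SK_1(A)$ is surjective, but its kernel may be larger than $E_{d+1}(A)$ (see \cite[\S 2.2]{Fasel}). Rao and van der Kallen showed that this does not happen for smooth algebras over perfect $C_1$-fields (\cite{RvdK}; see \cite{FRS} and \cite{BC} for later work). Their theorem is one of the places where smoothness is used in \cite[\S 3]{Fasel}, and Fasel points out in his introduction that singular surfaces are needed in order to work relative to an ideal. Over an algebraically closed field, Theorem \ref{along} removes this hypothesis from the theorem of Rao and van der Kallen.

\begin{thm}
Let $A$ be an affine $k$-algebra of dimension $d\geq 2$ and let $I\subset A$ be an ideal. Then the stabilization map
$$SL_{d+1}(A,I)/E_{d+1}(A,I)\to SK_1(A,I)$$
is an isomorphism.
\end{thm}

\begin{proof}
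Surjectivity is Bass's stability theorem. For injectivity, suppose first that $I=A$ and let $M\in SL_{d+1}(A)$ be stably elementary. A matrix of determinant $1$ which is the identity modulo the nilradical is elementary, so we may assume that $Z=\spec A$ is reduced.

Write $A=R/J$, where $R$ is a polynomial ring, and lift a stabilization $M\oplus\mathrm{Id}$ of $M$ to an elementary matrix over $R$. Over $R_{1+J}$, the diagonal entries of the second block are units. Elementary operations which are trivial modulo $J$ then bring this lift to the form $\tilde M\oplus\mathrm{Id}$. We thus find a smooth affine scheme $X\supset Z$ and a stably elementary matrix $\tilde M:X\to SL_{d+1}$ extending $M$.

By (\ref{fibre}), the morphism $\pi_j(SL_{d+1})\to\pi_j(SL)$ is an isomorphism for $j<d$ and an epimorphism for $j=d$. Its kernel $F$ for $j=d$ is the cokernel of
$$\pi_{d+1}(SL_{d+2})\to\pi_{d+1}(S_{d+2}),$$
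which has finite exponent by Lemma \ref{suslin}. The fibre of the map between the $d$-th Postnikov stages of $SL_{d+1}$ and $SL$ is $K(F,d)$. Hence the image of $\tilde M$ in the $d$-th stage of $SL_{d+1}$ comes from a class in $H^d(X,F)$. By Theorem \ref{along}(i), we may change $X$ so that this class is zero. The remaining obstructions to a null-homotopy of $\tilde M$ lie in $H^j(X,\pi_j(SL_{d+1}))$ for $d<j\leq\dim X$, and we kill them with Proposition \ref{moving}. For $X$ smooth and affine, the set of $\A^1$-homotopy classes of maps $X\to SL_{d+1}$ is $SL_{d+1}(\O(X))/E_{d+1}(\O(X))$ by \cite{AHW2} and \cite{Vorst}. So $\tilde M$ has become elementary, and $M$ is elementary.

In general, let $M\in SL_{d+1}(A,I)\cap E(A,I)$ and consider the double $A^\prime=A\times_{A/I}A$, which is an affine algebra of dimension $d$. The matrix $(\mathrm{Id},M)$ is stably elementary over $A^\prime$, hence elementary by the first case. The first projection $A^\prime\to A$ is split by the diagonal, so the kernel of $E_{d+1}(A^\prime)\to E_{d+1}(A)$ is $E_{d+1}(A^\prime,0\times I)$. This group contains $(\mathrm{Id},M)$, and the second projection gives $M\in E_{d+1}(A,I)$.
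\end{proof}


\end{document}
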